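\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\bH}{\mathbb H}
\newcommand{\sh}{\mathsf h}
\newcommand{\sn}{\mathsf n}
\newcommand{\tn}{\tilde n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\psum}{\sideset{}{'}\sum}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\begin{document}
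\title{The Huang--Yang formula uniformly in the spin, and its crossover to the Lee--Huang--Yang formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the ground state energy of a dilute Fermi gas with $q$ spin states to second order, with an error that is uniform in $q$. The second-order term is the renormalized sum of the ring diagrams. It reduces to the Huang--Yang term precisely when $qk_Fa\to0$, and it becomes the Lee--Huang--Yang term of the Bose gas when $qk_Fa\to\infty$. The result holds for every repulsive radial interaction of finite range, including hard spheres.
\end{abstract}

\tableofcontents

\section{Introduction and main result}

Two second-order formulas for dilute quantum gases date from 1957. Consider fermions with $q$ spin states, density $\rho$, Fermi momentum $k_F=(6\pi^2\rho/q)^{1/3}$ and scattering length $a$. The Huang--Yang formula \cite{HY,LY57} for their ground state energy per unit volume is
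\begin{equation}\label{HY}
e_q(\rho)\approx\frac35k_F^2\rho+\Big(1-\frac1q\Big)4\pi a\rho^2\Big(1+\frac{6(11-2\log2)}{35\pi}k_Fa\Big).
\end{equation}
For bosons, the Lee--Huang--Yang formula \cite{LHY} is
\begin{equation}\label{LHY}
e_{\rm B}(\rho)\approx4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}\Big).
\end{equation}
As $q\to\infty$ at fixed $\rho$ the exclusion principle loses its effect, yet \eqref{HY} does not turn into \eqref{LHY}. So \eqref{HY} cannot be uniform in $q$. The formal $1/q$ expansion of Furnstahl and Hammer \cite{FH} predicts that the particle-hole ring diagrams connect the two formulas; for the Bose limit see also \cite{JW}.

The rigorous results on \eqref{HY} concern fixed $q$. The term of order $a\rho^2$ was established in \cite{LSS}, and \cite{Lau} gives an almost optimal upper bound on the remainder for hard cores. For $q=2$, square-integrable potentials and comparable spin densities, Giacomelli, Hainzl, Nam and Seiringer \cite{GHNS1,GHNS2} proved the Huang--Yang formula with error $O(\rho^{7/3+1/120})$. Chen, Wu and Zhang \cite{CWZ} obtained it for every fixed $q$ and smooth potentials. For \eqref{LHY}, the lower bound is due to Fournais and Solovej \cite{FS}. The upper bound is due to Yau and Yin \cite{YY} and, with hard cores, to Basti, Brooks, Cenatiempo, Olgiati and Schlein \cite{BBCOS}. Ring sums have been justified for fermions at high density, see e.g.\ \cite{BNPSS,CHN,BLPS}.

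Here we prove one formula that is valid for all $q$ as soon as $\rho a^3$ is small. On the torus $\Lambda$ of side $L$, let
\[
H_N=-\sum_{j=1}^N\Delta_{x_j}+\sum_{i<j}V_\infty(x_i-x_j)
\]
be defined as a quadratic form on $\bigwedge^NL^2(\Lambda;\mathbb C^q)$. Potentials on $\Lambda$ are always understood to be periodized.

\begin{assumption}\label{ass}
The potential $V_\infty:\mathbb R^3\to[0,\infty]$ is measurable, radial and supported in $\{|x|\le R\}$. Its scattering length $a$, defined by $8\pi a=\inf\{\int2|\nabla f|^2+V_\infty|f|^2:\ f-1\in\dot H^1\}$, is positive.
\end{assumption}

Let $e(\rho_1,\dots,\rho_q)$ be the thermodynamic limit of the ground state energy per volume at spin densities $\rho_\sigma$. It is convex and symmetric \cite{Rob,Rue}. Hence $e_q(\rho)=e(\rho/q,\dots,\rho/q)$ is the lowest energy at total density $\rho$.

We write $\int_k=(2\pi)^{-3}\int dk$ for momenta and $\int_\omega=(2\pi)^{-1}\int d\omega$ for frequencies. Let $v_\sigma$ be the indicator function of the ball of radius $k_\sigma=(6\pi^2\rho_\sigma)^{1/3}$. The Lindhard function is $\chi=\sum_\sigma\chi_\sigma$, where
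\[
\chi_\sigma(k,\omega)=\int_pv_\sigma(p)(1-v_\sigma(p+k))\frac{2e}{e^2+\omega^2},\qquad e=|p+k|^2-|p|^2 .
\]
For equal spin densities we set
\begin{equation}\label{ring}
\cG(k,g)=\int_\omega\big[\log(1+g\chi)-g\chi\big]+\frac{g^2\rho^2}{2k^2},\qquad \cR=\frac12\int_k\cG(k,8\pi a).
\end{equation}
By scaling, $\cR=4\pi k_Fa^2\rho^2\,\Phi(qk_Fa)$ for a universal function $\Phi$. We will see that $\Phi$ is strictly increasing, with
\begin{equation}\label{limits}
\Phi(0^+)=\frac{6(11-2\log2)}{35\pi},\qquad \Phi(x)\sim\frac{128}{15\sqrt\pi}\sqrt{\frac x{6\pi^2}}\quad(x\to\infty).
\end{equation}
In particular $k_Fa\,\Phi(qk_Fa)$ is comparable to $Y=k_Fa+\sqrt{\rho a^3}$, uniformly in $q$.

\begin{theorem}[Second-order formula, uniform in the spin]\label{main}
There is a universal $\gamma>0$ with the following property. Under Assumption \ref{ass} there is $C$, depending only on $R/a$, such that for all $q\ge1$ and $\rho a^3\le1/C$,
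\[
\Big|e_q(\rho)-\frac35k_F^2\rho-\Big(1-\frac1q\Big)4\pi a\rho^2\big(1+k_Fa\,\Phi(qk_Fa)\big)\Big|\le Ca\rho^2\,Y^{1+\gamma}.
\]
\end{theorem}

Thus, for $q\ge2$, the last term of \eqref{HY} is asymptotically correct in the dilute limit if and only if $qk_Fa\to0$, that is, $q^2\rho a^3\to0$. When $q^2\rho a^3\to\infty$ it has to be replaced by the last term of \eqref{LHY}.

For small $qk_Fa$ the proof allows arbitrary spin densities. Define
\[
I_{\sigma\tau}(k)=\frac12\int_\omega\chi_\sigma\chi_\tau,\qquad F(\rho_\sigma,\rho_\tau)=(8\pi)^2\int_k\Big(\frac{\rho_\sigma\rho_\tau}{2k^2}-I_{\sigma\tau}(k)\Big).
\]
The $\omega$-integration produces the usual energy denominator $1/(e+e')$, so $F$ is the integral evaluated in closed form in \cite{GHNS1}; see also \cite[Section 1]{GHNS2}. We use two consequences of that formula. The function $F$ is H\"older continuous with exponent $1/3$ on bounded subsets of $[0,\infty)^2$, and at equal densities it gives the constant in \eqref{HY}.

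\begin{theorem}[Arbitrary spin densities]\label{weak}
Let $\kappa>0$ and $k_F=\max_\sigma k_\sigma$. There is $C$, depending only on $R/a$ and $\kappa$, such that for $k_Fa\le1/C$ and $qk_Fa\le(k_Fa)^\kappa$,
\[
\Big|e(\rho_1,\dots,\rho_q)-\frac35\sum_\sigma k_\sigma^2\rho_\sigma-\sum_{\sigma<\tau}\big(8\pi a\rho_\sigma\rho_\tau+a^2F(\rho_\sigma,\rho_\tau)\big)\Big|\le Ck_F^5(qk_Fa)^{2+\frac1{12}}.
\]
\end{theorem}

For $q=2$ this contains the main theorem of \cite{GHNS2}, with error $O(\rho^{7/3+1/36})$. Our exponents are not optimal, and we do not compute $\gamma$. Unequal spin densities outside the range of Theorem \ref{weak} are not treated.

\section{Key ingredients in the proof}

\noindent\textbf{Notation.} We use units of length, fixed below, in which $a$ is small. Constants $c,C$ may depend on $R/a$ and on auxiliary parameters such as $n,\kappa,\varepsilon$, but never on $q$, $L$ or $\sup V$. We write $X\prec X'$ if for every $\varepsilon>0$ we have $X\le C_\varepsilon a^{-\varepsilon}X'$ for small $a$. Throughout, $K=a^{-\varepsilon}$ with $\varepsilon>0$ arbitrarily small. Terms that vanish as $L\to\infty$, with all other parameters fixed, are omitted.

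We fix a smooth radial $\theta$ with $1_{|p|\le1}\le\theta\le1_{|p|\le2}$, and put $P_M=\theta(-i\nabla/M)$ and $Q_M=1-P_M$. A superscript indicates the variable on which they act. Finally, $B_r=\{|x|\le r\}$ and $\la x\ra=(1+x^2)^{1/2}$.

\subsection{The grand canonical Hamiltonian}

On the fermionic Fock space $\mathcal F$ we consider
\begin{equation}\label{GC}
\cH=\sum_\sigma\int a^*_{x\sigma}(-\Delta-\mu_\sigma)a_{x\sigma}+\frac12\sum_{\sigma,\tau}\iint V_{\sigma\tau}(x-y)a^*_{x\sigma}a^*_{y\tau}a_{y\tau}a_{x\sigma},
\end{equation}
where $V_{\sigma\tau}=V$ for $\sigma\ne\tau$ and $V_{\sigma\sigma}=sV$ with $0\le s\le1$. Let $E(\mu)=\lim L^{-3}\inf\cH$ for $V=V_\infty$ and $s=1$. By the equivalence of ensembles \cite{Rob,Rue},
\begin{equation}\label{Leg}
e(\rho_1,\dots,\rho_q)=\sup_\mu\Big(E(\mu)+\sum_\sigma\mu_\sigma\rho_\sigma\Big).
\end{equation}

Given Fermi energies $\epsilon_\sigma$, put $h_\sigma=-\Delta-\epsilon_\sigma$, $k_\sigma=(\epsilon_\sigma)_+^{1/2}$ and $\rho_\sigma=k_\sigma^3/6\pi^2$. We identify $v_\sigma$ with the projection $1(h_\sigma\le0)$. The excitation energy and the density fluctuations relative to the Fermi sea are
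\[
\bH_0=\sum_\sigma\Big(\int a^*_{x\sigma}h_\sigma a_{x\sigma}-\tr h_\sigma v_\sigma\Big)\ge0,\qquad\tn_\sigma(x)=n_\sigma(x)-L^{-3}\tr v_\sigma,
\]
with $n_\sigma(x)=a^*_{x\sigma}a_{x\sigma}$. Without an index, $n$ and $\tn$ are summed over the spins. We work in two regimes, and in both $\lambda=a\rho$.
\begin{itemize}
\item[(W)] \emph{Weak coupling.} Here $\epsilon_\sigma\in[-1,4]$ are arbitrary, $\rho:=q$ is a reference density, and $\lambda\le a^\kappa$. We set $s_*=0$ and $\ell_*=\lambda^{1/11}$. Primed sums run over distinct spins $\sigma\ne\tau$.
\item[(R)] \emph{Ring regime.} Here $\epsilon_\sigma=k_F^2$, $\rho=\sum\rho_\sigma$, $k_F^2+8\pi a\rho=1$ and $\lambda\ge a^{\kappa_0}$, where $\kappa_0\le1/20$ is a universal constant fixed in Section \ref{secR}. We set $s_*=1$ and $\ell_*=a^{\kappa_0}$. Primed sums are unrestricted.
\end{itemize}
In both regimes $\rho$ is comparable to $\min(q,1/a)$, and the second-order energy is $O(\lambda^2)$. The chemical potentials are
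\begin{equation}\label{mu}
\mu_\sigma=\epsilon_\sigma+8\pi a\psum_\tau\rho_\tau .
\end{equation}

Fix a radial $0\le w_1\in C_c^\infty(B_{1/2})$ with $\int w_1=1$. Let $w_\ell=\ell^{-3}w_1(\cdot/\ell)$ and $W_\ell=w_\ell*w_\ell$. Let $\ell_0=C_0a\ge R$, with $C_0$ large. For $\ell\ge\ell_0$, the Born series gives a unique $g_\ell$ such that $V_\ell=g_\ell W_\ell$ has scattering length $a$. It also gives $|\ell\partial_\ell g_\ell|\le Ca$ and
\begin{equation}\label{Born}
g_\ell=8\pi a+\int_k\frac{\hat V_\ell^2}{2k^2}+O\Big(\frac{a^3}{\ell^2}\Big),\qquad|\hat V_\ell(k)-8\pi a|\le Ca\Big(\frac a\ell+\min(1,\ell^2k^2)\Big).
\end{equation}

\subsection{Heuristic ideas}

Instead of constructing correlated trial states or completing squares as in \cite{GHNS1,GHNS2}, we differentiate the energy along paths of Hamiltonians. This yields upper and lower bounds together.

The first path deforms $V_\infty$ into the soft potential $V_{\ell_*}$ at constant scattering length. The derivative of the energy is $\frac12\int\dot VG$, where $G$ is the pair density of a ground state. Within the range of the potential, $G$ is nearly a multiple of the square of the scattering solution $f$. Since $\int\dot Vf^2=0$, the energy hardly changes, whatever that multiple is.

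The second path switches on the soft interaction:
\[
\cH_t=\bH_0+\frac t2\psum_{\sigma,\tau}\iint V_{\ell_*}(x-y)\tn_\sigma(x)\tn_\tau(y),\qquad0\le t\le1 .
\]
In regime (W) the derivative is given by second-order perturbation theory. In regime (R), commutator identities and a law of large numbers determine the density response at non-zero frequency. This bounds the density fluctuations from below. They could still carry extra weight near frequency zero. We exclude this with a sum rule of Galitskii--Migdal type \cite{GM}: three non-negative terms have a known sum, and our lower bounds on them exhaust it.

\subsection{Main propositions and the proofs of the theorems}

Let $E_{\rm soft}=L^{-3}\inf\cH_1$ and
\[
E_*=\sum_\sigma\Big(\frac35k_\sigma^2-\mu_\sigma\Big)\rho_\sigma+\frac{g_{\ell_*}}2\psum_{\sigma,\tau}\rho_\sigma\rho_\tau-\frac{s_*}2V_{\ell_*}(0)\rho .
\]

\begin{proposition}[Softening]\label{Psoft}
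In both regimes, $|E(\mu)-E_*-E_{\rm soft}|\prec\lambda^2\ell_*$.
\end{proposition}

\begin{proposition}[Weak coupling]\label{PW}
In regime (W), $|E_{\rm soft}+\frac12\sum_{\sigma\ne\tau}\int_k\hat V_{\ell_*}^2I_{\sigma\tau}|\prec\lambda^2\ell_*$.
\end{proposition}

\begin{proposition}[Ring sum]\label{PR}
In regime (R), $|E_{\rm soft}-\frac12\int_k\int_\omega\log(1+\hat V_{\ell_*}\chi)|\le C\ell_*^3\le C\lambda^2\ell_*$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{main} and \ref{weak}]
\emph{The integrals.} For $k_\sigma\le2$ the Lindhard function obeys the elementary bounds
\begin{equation}\label{Lind}
\int_\omega\chi_\sigma=\int_pv_\sigma(p)(1-v_\sigma(p+k))\le\rho_\sigma,\qquad\chi_\sigma\le C\rho_\sigma\min\Big(\frac1{k^2+k_\sigma^2},\frac{\la k\ra^2}{\omega^2}\Big).
\end{equation}
Moreover $|\rho_\sigma\rho_\tau/2k^2-I_{\sigma\tau}|\le C\rho_\sigma\rho_\tau k^{-2}\la k\ra^{-2}$. For bounded $k$ this follows from \eqref{Lind}. For large $k$, expand the energy denominator around $2k^2$ and note that the linear term integrates to zero. For equal densities we have
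\[
\frac{\partial_g\cG}g=\frac{\rho^2}{k^2}-\int_\omega\chi^2+\int_\omega\frac{g\chi^3}{1+g\chi},\qquad\text{so}\qquad|\partial_g\cG|\le\frac{Cg\rho^2}{k^2\la k\ra^2}\quad\text{if }g\rho\le C .
\]
The identity shows that $\Phi$ is strictly increasing, and that $\cR=\frac12q^2a^2F(\rho/q,\rho/q)+O(\lambda^3)$ if $k_F\ge1/2$. If $k_F\to0$ at fixed $\rho$ and $a$, then $\chi\to2\rho k^2/(k^4+\omega^2)$, so $\cG$ tends to the Lee--Huang--Yang integrand $\sqrt{k^4+2g\rho k^2}-k^2-g\rho+g^2\rho^2/2k^2$. Dominated convergence gives \eqref{limits}.

Now combine the three propositions, insert \eqref{Born}, and replace $\hat V_{\ell_*}$ by $8\pi a$ using the bounds just obtained. In regime (R) we also use
\[
\int_k\int_\omega\hat V_{\ell_*}\chi-V_{\ell_*}(0)\rho=-q\int_p\int_{p'}v(p)v(p')\hat V_{\ell_*}(p-p')=-\frac{8\pi a\rho^2}q+O(\lambda\ell_*^2),
\]
together with $\ell_*\le\lambda$. The result is
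\begin{equation}\label{gc}
\Big|E(\mu)+\sum\mu_\sigma\rho_\sigma-e_{\rm mf}-\cC\Big|\prec\lambda^2\ell_*,\qquad e_{\rm mf}=\frac35\sum k_\sigma^2\rho_\sigma+4\pi a\psum\rho_\sigma\rho_\tau .
\end{equation}
Here $\cC=a^2\sum_{\sigma<\tau}F(\rho_\sigma,\rho_\tau)$ in regime (W), and $\cC=\cR-4\pi a\rho^2/q$ in regime (R). By \eqref{Leg} this is a lower bound on $e$. For the upper bound we locate the supremum in \eqref{Leg}, using that \eqref{mu} is a subgradient of $e_{\rm mf}$.

\emph{Theorem \ref{weak}.} Choose units with $k_F=1$. Maximize the concave function in \eqref{Leg} over those $\mu'\ge0$ that arise through \eqref{mu} from some $\epsilon'\in[-1,4]^q$. Let $\rho'_\sigma$ be the corresponding densities. The Hessian of $e_{\rm mf}$ is at least $c$. So, up to the error in \eqref{gc}, the value at $\mu'$ is at most
\begin{equation}\label{Breg}
e_{\rm mf}(\rho_1,\dots,\rho_q)-c\sum_\sigma|\rho_\sigma-\rho_\sigma'|^2+\cC(\rho_1',\dots,\rho_q').
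\end{equation}
Since $|\cC|\le C\lambda^2$, a maximizer satisfies $|\rho'_\sigma-\rho_\sigma|\le C\lambda$, and hence $\epsilon'_\sigma<4$. Also $\epsilon_\sigma'>-1$, because $\mu'_\sigma\ge0$. The map $\epsilon'\mapsto\mu'$ is a small Lipschitz perturbation of the identity, hence open. The maximizer is therefore a local, and so a global, maximizer on $\{\mu'\ge0\}$. Negative values need not be considered, since $E$ is constant in $\mu'_\sigma\le0$. By H\"older continuity, replacing $\rho'_\sigma$ by $\rho_\sigma$ changes $\cC$ by $O(\lambda^{7/3})$. The total error is $\prec\lambda^{2+1/11}$, and thus $O(\lambda^{2+1/12})$ because $\lambda\le a^\kappa$.

\emph{Theorem \ref{main}.} Choose units with $k_F^2+8\pi a\rho=1$. Then $Y$ is comparable to $a$, and we need an error $O(\lambda^2a^\gamma)$. If $\lambda\le a^{\kappa_0/2}$, this follows with $\gamma=\kappa_0/24$ from Theorem \ref{weak} and the expansion of $\cR$ above.

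Otherwise \eqref{gc} for regime (R) applies, after rescaling, to every $\rho'\in[\rho/2,2\rho]$. By symmetry and concavity it suffices to take all $\mu_\sigma$ equal in \eqref{Leg}. Now $e_{\rm mf}''\ge c/\rho$. Also $|\cC|+\rho|\partial_\rho\cC|\le C$, because $3\rho\partial_\rho\cR=5\cR+a\partial_a\cR$. As in \eqref{Breg}, the supremum is attained at some $\rho'$ with $|\rho'-\rho|\le C\sqrt\rho$, and $\cC$ changes by $O(\rho^{-1/2})=O(\ell_*^3)$. Finally $\cR/q=O(\lambda^2\sqrt a)$.
\end{proof}

\noindent\textbf{Organization of the paper.} Section \ref{secP} contains pointwise bounds on ground states and some operator bounds. Propositions \ref{Psoft}, \ref{PW} and \ref{PR} are proved in Sections \ref{secS}, \ref{secW} and \ref{secR}.

\section{Preliminaries}\label{secP}

We consider \eqref{GC} with $|\mu_\sigma|\le C$, for two kinds of interaction.
\begin{itemize}
\item \emph{Hard:} $s=1$, and $V\ge0$ is bounded, radial and supported in $B_\ell$ with $\ell=\ell_0$. Its scattering length lies in $[a/2,2a]$.
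\item \emph{Soft:} $V=tV_\ell$ with $0\le t\le1$ and $\ell_0\le\ell\le\ell_*$. We then put $\delta=\sqrt{a/\ell}$.
\end{itemize}
Let $\mathfrak a$ be the scattering length of $V$, and let $f$ solve $(-2\Delta+V)f=0$ with $f\to1$ at infinity. Recall that $f$ is radially non-decreasing, $(1-\mathfrak a/|x|)_+\le f\le1$ and $\int Vf=8\pi\mathfrak a$. Along a path of potentials, $8\pi\dot{\mathfrak a}=\int\dot Vf^2$.

Let $\Psi$ be a normalized ground state of $\cH$ with definite particle numbers and total momentum. Expectations $\la\cdot\ra$ are taken in $\Psi$ and are translation invariant. Along our paths $\inf\cH$ is locally Lipschitz, with derivative $\la\dot\cH\ra$ almost everywhere.

\subsection{Pointwise bounds}

Put $\cL=\cH-\inf\cH$. It is non-negative on all of $\mathcal F$, which is the reason for working grand canonically. For $X=(x_1,\dots,x_n)$ define
\[
\psi_n(X)=(a_{x_n\sigma_n}\cdots a_{x_1\sigma_1}\Psi)_{\sigma_1,\dots,\sigma_n}\in\mathcal F\otimes\mathbb C^{q^n},\qquad u_n=\rho^{-n/2}\psi_n .
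\]
Spin indices are usually suppressed, and they are summed in all norms. Let $\cV(x)=\sum_\tau V_{\sigma\tau}*n_\tau(x)\ge0$, where $\sigma$ is the spin attached to $x$. Commuting the annihilation operators through $\cL\Psi=0$ gives
\begin{equation}\label{hier}
\Big(\cL+\sum_i(-\Delta_i-\mu_{\sigma_i})+\sum_{i<j}V_{\sigma_i\sigma_j}(x_i-x_j)\Big)u_n=-\sum_iJ_i,\qquad J_i=\cV(x_i)u_n .
\end{equation}
We often use Kato's inequality $\|y\|\Delta\|y\|\ge\re\la y,\Delta y\ra$ for functions with values in a Hilbert space. Its application to reduced densities is in the spirit of \cite{HO}.

\begin{lemma}\label{point}
Let $\bar\rho=\min(q,1/\mathfrak a)$ if $s=1$, and $\bar\rho=q$ otherwise. For each $n$ and small $a$, $\|\psi_n(X)\|^2\le C\bar\rho^{\,n}$. For hard interactions, $\|u_n(X)\|\le Cf(x_i-x_j)$ for all $i\ne j$.
\end{lemma}

\begin{proof}
We claim that for every $A>0$, every cube $D$ of side between $1$ and $2$, and every $\Xi\in\mathcal F$,
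\begin{equation}\label{local}
\int_D\big(\|\nabla a_x\Xi\|^2+\la a_x\Xi,\cV(x)a_x\Xi\ra\big)\ge A\int_D\|a_x\Xi\|^2-C_A\bar\rho\|\Xi\|^2 .
\end{equation}
As in \cite{LYng}, divide $D$ into Neumann cells of side $b$ and drop the interactions between cells. By the Pauli principle, $m$ particles in a cell have energy at least $\pi^2b^{-2}(m-q)$. This gives \eqref{local} with $q$ in place of $\bar\rho$.

For $s=1$, choose $b$ so that $\mathfrak a/b^3$ is a large constant multiple of $A$. Suppose first that $\ell\le b/6$. Let $\psi(x,y)$ be a two-particle function in a cell, and let $\bar\psi(y)$ be its mean in $x$. For $y$ in the middle third of the cell, interpolate between $\psi(\cdot,y)$ on $y+B_{b/6}$ and the constant $\bar\psi(y)$ outside $y+B_{b/3}$. The definition of $\mathfrak a$ and Poincar\'e's inequality give $\mathfrak a|\bar\psi(y)|^2\le C\int(|\nabla_x\psi|^2+V|\psi|^2)dx$. Integrating in $y$ and using Poincar\'e's inequality again, we see that two particles have energy at least $c\mathfrak a/b^3$. Grouping into pairs, $m$ particles have energy at least $A(m-1)$. There are $C_A/\mathfrak a$ cells, so \eqref{local} follows.

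If $\ell>b/6$, the interaction is soft, and we use cells of side $c\ell$. The interaction energy in a cell is at least $c\mathfrak a\ell^{-3}m(m-1)\ge Am-A-CA^2\ell^3/\mathfrak a$. There are $C\ell^{-3}\le C_A/\mathfrak a$ cells, so \eqref{local} follows again.

By \eqref{hier},
\[
\tfrac12\Delta\|\psi_n\|^2\ge\|\nabla_1\psi_n\|^2+\la\psi_n,\cV(x_1)\psi_n\ra-C\|\psi_n\|^2 .
\]
Let $\varpi$ be the periodization of $e^{-\la x\ra}$, so that $|\Delta\varpi|\le C\varpi$. Put $Z_n=\sup_X\int\prod_i\varpi(x_i'-x_i)\|\psi_n(X')\|^2dX'$. Integrate the last inequality against this weight, and apply \eqref{local} in the first variable, cube by cube. This gives $cAZ_n\le CZ_n+C_A\bar\rho Z_{n-1}$, hence $Z_n\le C\bar\rho^{\,n}$ for large $A$. The mean value inequality for subsolutions gives the first claim.

For hard interactions, $(-\Delta+V(x_i-x_j)-C)\|u_n\|\le0$. On $B_b$, with $b$ a small constant, put $\tilde f=(2-|x|^2/b^2)f$. Since $f$ is non-decreasing, $(-2\Delta+V)\tilde f\ge12b^{-2}f>C\tilde f$. The maximum principle on $\{|x_i-x_j|<b\}$ gives the second claim.
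\end{proof}

Until Section \ref{secR} we take $s=t=1$ in regime (R). Hence $\|u_n\|_\infty\le C$.

\subsection{High momenta}

Call $\mathsf A$ an \emph{$M$-smearing} if it is the convolution on $\Lambda^n$ with a measure whose variation has mass at most $C$ and one-particle marginals bounded by $CM^3$. Examples are $P_M^1\cdots P_M^n$ and the cutoff $\theta(\cdot/M)$ on the total momentum, for $M\ge1$.

\begin{lemma}\label{high}
Let $\mathsf A$ be an $M$-smearing. Then $\|\mathsf AJ_i\|_\infty\le C(1+\sqrt aM^{3/2})$. For soft interactions and $j=1,2$,
\begin{gather}
\|Q_K^1\cdots Q_K^ju_n\|_\infty\le C\delta^j,\qquad\|\mathsf AQ_K^1\cdots Q_K^jJ_i\|_\infty\le C\big(\delta^j+\sqrt aM^{3/2}\delta^{j-1}\big),\label{Qj}\\
\|\partial^\alpha u_n\|_\infty\le C\ell^{-|\alpha|}\max_{n'\le n+2|\alpha|}\|u_{n'}\|_\infty .\label{der}
\end{gather}
\end{lemma}

\begin{proof}
By the anticommutation relations,
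\begin{equation}\label{cre}
\Big\|\int a_z^*\Xi(z)dz\Big\|^2\le\int\|\Xi(z)\|^2dz+\iint\|a_{z'}\Xi(z)\|\,\|a_z\Xi(z')\|\,dz\,dz' .
\end{equation}
Write $J[U]=\sqrt\rho\int V(x_i-z)a_z^*U(X,z)dz$, so that $J_i=J[u_{n+1}]$, and let $U^+=\rho^{-1/2}a_{z'}U$. The convolution of $V$ with a marginal of $\mathsf A$ has $L^1$ norm at most $C\|V\|_1$ and supremum at most $C\|V\|_1M^3$. Since $a\rho\le C$, for soft $V$ we obtain
\begin{equation}\label{JU}
\|\mathsf AJ[U]\|_\infty\le C\big(\sqrt aM^{3/2}\|U\|_\infty+\|U^+\|_\infty\big).
\end{equation}
This gives the first claim. For hard $V$, Lemma \ref{point} lets us replace $\|V\|_1$ by $\int Vf\le Ca$, and the first claim follows as well.

Let $N_{j,n}(K)=\max_{j\le n'\le n}\|Q_K^1\cdots Q_K^ju_{n'}\|_\infty$, so $N_{0,n}\le C$. Put $K'=K/8$. We claim, for any large $K$,
\begin{equation}\label{src}
\|\mathsf AQ_K^1\cdots Q_K^jJ_i\|_\infty\le C\big(\sqrt aM^{3/2}N_{j-1,n+1}(K')+N_{j,n+2}(K')\big).
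\end{equation}
For $i>j$ this is \eqref{JU}, as $Q_K=Q_KQ_{K'}$. For $i\le j$, let $U$ be $u_{n+1}$ with the $j-1$ cutoffs other than $Q_K^i$ applied. Split
\[
U=Q^i_{K'}U+P^i_{K'}Q^z_{K'}U+P^i_{K'}P^z_{K'}U .
\]
The first two terms carry $j$ high-momentum cutoffs, and \eqref{JU} applies with the smearing $\mathsf AQ_K^i$. In the third term the momenta of $x_i$ and $z$ add up to at most $4K'$, also after multiplication by $V(x_i-z)$. After $Q_K^i$ is applied, the momentum of $z$ is therefore at least $4K'$. So in the double integral of \eqref{cre} we may replace $a$ by $Q_{K'}a$. This replaces $U^+$ by $Q^{z'}_{K'}U^+$ in \eqref{JU}, and proves \eqref{src}.

Let $D_M=P_{2M}^{\otimes n}-P_M^{\otimes n}$ for $M=K/2,K,2K,\dots$, so that $Q_K^1=\sum_MD_MQ_K^1$. On $L^\infty$ we have $\|e^{t\Delta}D_M\|\le Ce^{-ctM^2}$. Since $\cL\ge0$, the operator $(\cL-\Delta-\sum\mu_{\sigma_i})^{-1}D_M$ has norm at most $CM^{-2}$ on $L^\infty$. Apply it to \eqref{hier}, writing $D_M=D_MP_{4M}^{\otimes n}$. The pair potentials contribute at most $C\sum_MM^{-2}a\min(M^3,\ell^{-3})\le C\delta^2$. With \eqref{src} we get
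\[
N_{j,n}(K)\le C\big(\delta^2+\sqrt a\,N_{j-1,n+1}(K')+K^{-2}N_{j,n+2}(K')\big).
\]
Iterate $\lceil1/\varepsilon\rceil$ times, first for $j=1$ and then for $j=2$, and use $\sqrt a\le\delta$. Together with \eqref{src} this gives \eqref{Qj}.

Finally, $\nabla(\cL+\ell^{-2}-\Delta)^{-1}$ has norm at most $C\ell$ on $L^\infty$, and $|\partial^\beta V|\le C\ell^{-2-|\beta|}$. By \eqref{cre}, $\|(\partial^\beta\cV)\partial^{\beta'}u_n\|_\infty\le C\ell^{-1-|\beta|}\max_{n'\le n+2}\|\partial^{\beta'}u_{n'}\|_\infty$. Differentiating \eqref{hier} now gives \eqref{der} by induction on $|\alpha|$.
\end{proof}

\subsection{Some operator bounds}

Let $\sh=\lambda^2+L^{-3}\la\bH_0\ra$. Let $\sn=\sum_\sigma\sn_\sigma$ be the expected number, per volume, of particles outside and holes inside the Fermi balls. The shell $\{|h_\sigma|\le e\}$ has volume at most $Ce$ for $e\le1$, so
\begin{equation}\label{shell}
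\sn\le Cqe+\sh/e\qquad(0<e\le1).
\end{equation}
Suppose $|\hat\varphi|,|\hat\varphi'|\le1$, and let $Z$ be a bounded even operator acting on spins other than $\sigma$. Then
\begin{equation}\label{wick1}
\big|\big\la\big(a_\sigma^*(\varphi)a_\sigma(\varphi')-\la\varphi',v_\sigma\varphi\ra\big)Z\big\ra\big|\le C\|Z\|(\|\varphi\|_2+\|\varphi'\|_2)\sqrt{\sn_\sigma}.
\end{equation}
Indeed, after normal ordering with respect to the Fermi sea, each term annihilates a particle or a hole in one of the two copies of $\Psi$.

For $2\le M\le1/a$ write $(P_Ma)_{x\sigma}=c+d^*$, where $c=(P_M(1-v_\sigma)a)_{x\sigma}$ annihilates a particle and $d=(v_\sigma a)_{x\sigma}^*$ annihilates a hole. The density fluctuation of this field is
\[
\tn_\sigma^M(x)=c^*c-d^*d+b+b^*,\qquad b=b_\sigma(x)=dc .
\]
Put $\Gamma^M(x-y)=\sum_{\sigma\ne\tau}\la\tn^M_\sigma(x)\tn^M_\tau(y)\ra$.

\begin{lemma}\label{exc}
In regime (W), with $\alpha=\sqrt{qM\sh}$, we have $\sum_\sigma\|b_\sigma\Psi\|\prec\alpha$ and
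\[
|\Gamma^M|\prec\alpha^2+\alpha\sqrt{M^3q},\qquad\Big|\Gamma^M(x-y)-2\re\sum_{\sigma\ne\tau}\la b_\sigma(x)b_\tau(y)\ra\Big|\prec\alpha^2+\alpha\sqrt{M^3\sn}.
\]
The same holds if the sums are restricted to a subset of the spins.
\end{lemma}

\begin{proof}
Split $c=\sum_{j\ge0}c_j$ and $d=\sum_{j\ge0}d_j$, where $|h_\sigma|\le a^2$ for $j=0$ and $2^{j-1}a^2<|h_\sigma|\le2^ja^2$ for $j\ge1$. There are $O(|\log a|)$ terms. Then $\tn_\sigma^M=b+D+b^*+D^*$, with
\[
b=\sum_j(d_{\le j}c_j-c_{<j}d_j),\qquad D=\sum_j\big[(c_{<j}+\tfrac12c_j)^*c_j-(d_{<j}+\tfrac12d_j)^*d_j\big].
\]
In each summand the left factor has squared norm at most $CM2^ja^2$. The right factor applied to $\Psi$ has squared norm at most $C(\sh_\sigma+a^4)/(2^ja^2)$, where $\sh_\sigma$ is the contribution of spin $\sigma$ to $L^{-3}\la\bH_0\ra$. Hence $\sum_\sigma(\|b_\sigma\Psi\|+\|D_\sigma\Psi\|)\prec\alpha$. Also $\|b^*_\sigma\|^2\le CM^3$, $\|D_\sigma^*\Psi\|^2\prec M^3\sn_\sigma$, and $\sn\le Cq$ by Lemma \ref{point}.

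Let $Z,Z'\in\{b,D\}$. Then $|\sum_{\sigma\ne\tau}\la Z_\sigma^*Z'_\tau\ra|\prec\alpha^2$. Operators of different spins commute, so
\begin{equation*}
\Big\|\sum_{\sigma:\,\sigma\ne\tau}Z_\sigma^*\Psi\Big\|^2\le\sum_\sigma\|Z_\sigma^*\Psi\|^2+\Big(\sum_\sigma\|Z_\sigma\Psi\|\Big)^2 .
\end{equation*}
The Cauchy--Schwarz inequality now bounds $\sum_{\sigma\ne\tau}\la Z_\sigma Z'_\tau\ra$ as claimed. Unless both factors are $b$, we may take $Z=D$.
\end{proof}

\section{Softening the interaction}\label{secS}

\subsection{The pair density at short distances}

In this subsection a bar denotes the average over a sphere centered at the origin.

\begin{lemma}\label{two}
Let $1\le M\le1/\ell$. Let $y$ take values in a Hilbert space, with $\|y\|\le\Sigma M^{-2}$ and $\|(-2\Delta+V)y\|\le\Sigma$ on $B_{2/M}$. Then there is a vector $d$ with $\|d\|\le2\Sigma M^{-2}$ such that, on $B_{2\ell}$,
\[
\|\bar y-fd\|\le C\ell^2\Sigma,\qquad\overline{\|y-\bar y\|^2}\le C\ell^2\Sigma^2M^{-2}.
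\]
In particular $\overline{\|y\|^2}=f^2\|d\|^2+O(\ell^2\Sigma^2M^{-2})$. If $y$ is odd, then $d=0$.
\end{lemma}

\begin{proof}
Take $d=\bar y(2\ell)/f(2\ell)$. Then $-2\Delta\|\bar y-fd\|\le\Sigma$ on $B_{2\ell}$ with zero boundary values, which gives the first bound. The radial function $N=(\overline{\|y-\bar y\|^2})^{1/2}$ vanishes at $0$ and satisfies $(-\Delta+2/r^2)N\le\Sigma/2$. Since $(-\Delta+2/r^2)r=0$ and $(-\Delta+2/r^2)r^2=-4$, the maximum principle gives $N\le C\Sigma r/M-\Sigma r^2$ on $B_{2/M}$.
\end{proof}

Let $G(x-y)=\|\psi_2(x,y)\|^2$, where for $s=0$ only the components with $\sigma_1\ne\sigma_2$ are kept. Define $G^<$ in the same way from $P^1_{6K}P^2_{6K}\psi_2$, and $G^=$ from the components of $\psi_2$ with $\sigma_1=\sigma_2$. Write $\osc G=\sup G-\inf G$.

\begin{lemma}\label{pair}
Let $U$ be radial and supported in $B_\ell$, with $\int Uf^2=0$.
\begin{itemize}
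\item[(a)] If $V$ is hard and $|U|\le V+U_1$, with $U_1$ radial and $\|U_1\|_1\le Ca$, then $|\int UG|\le C\rho^2a^{7/3}$.
\item[(b)] If $V$ is soft, then $\int V_\ell G^=\le C\rho^2a\ell^2$.
\item[(c)] If $V$ is soft and $s\in\{0,1\}$, then $|G-G^<|\le C\rho^2\delta^2$. If moreover $\|U\|_1\le Ca$, then
\[
\Big|\int UG\Big|\prec a\ell^2(\osc G+\rho^2\delta^2).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $u(r)=u_2(r/2,-r/2)$, a bounded function on $\mathbb R^3$. Let $\cP$ be the momentum of $\Psi$ minus the total momentum operator. It commutes with $\cL$, and $u_2(x+r/2,x-r/2)=e^{ix\cdot\cP}u(r)$. So \eqref{hier} becomes
\[
(\mathcal B-2\Delta+V)u=S,\qquad\mathcal B=1+\cL+\tfrac12\cP^2,\qquad S=(1+\mu_{\sigma_1}+\mu_{\sigma_2})u-J_1-J_2 .
\]
We keep only the spin components in question; in (b) the potential is $sV$.

Let $\Pi_M=1(M^2\le\mathcal B<4M^2)$ for $M=1,2,4,\dots$. Then $\|u\|^2=\sum_M\|\Pi_Mu\|^2$. Since $\Pi_M=\Pi_M\theta(\cP/3M)$, Lemma \ref{high} gives
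\[
\|\Pi_MS\|_\infty\le\Sigma_M:=C(1+\sqrt aM^{3/2}).
\]
By Kato's inequality, $y=\Pi_Mu$ satisfies $\|y\|\le\Sigma_MM^{-2}$, and hence $\|(-2\Delta+V)y\|\le5\Sigma_M$. Applying Lemma \ref{two} for $M\le1/\ell$, we find on $B_\ell$
\begin{equation}\label{pieces}
\big|\overline{\|u\|^2}-\mathrm{const}\cdot f^2\big|\le C\sum_M\Sigma_M^2M^{-2}\min(\ell^2,M^{-2})\le C\ell^2 .
\end{equation}
For equal spins $u$ is odd, so the constant vanishes. This proves (b).

(a) By \eqref{pieces}, the errors integrated against $U_1$ are $O(a^3)$. It remains to integrate them against $V$. If $\|(-2\Delta+V)z\|\le C\Sigma_M$, testing with a cutoff function times $z$ gives
\[
\int_{B_\ell}V\|z\|^2\le C\int_{B_{2\ell}}\big(\ell^{-2}\|z\|^2+\Sigma_M\|z\|\big).
\]
For $M\le1/\ell$ we take $z=y-fd$. By Lemma \ref{two}, both $\int V\|z\|^2$ and the cross term $\int Vf\|d\|\|\bar z\|$ are at most $Ca^3\Sigma_M^2M^{-2}$. These bounds sum to $O(a^3)$. For $M>1/\ell$ we take $z=y$, or else use $\|y\|\le\|u\|\le Cf$. This gives
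\[
\int V\|y\|^2\le C\min\big(a^3\Sigma_M^2M^{-2},\,a\Sigma_MM^{-2}\big)\le C\min\big(a^4M,\,a^{3/2}M^{-1/2}\big),
\]
which sums to $O(a^{7/3})$.

(c) Let $\Pi_0=1(|\cP|\le4K)$. We use two consequences of momentum conservation. First, $\Pi_0^\perp$ annihilates the range of $P_K^1P_K^2$, and $1-P_K^1P_K^2=Q^1_K+P_K^1Q_K^2$. Second, on the range of $\Pi_0(1-Q_K^1Q_K^2)$ both momenta are at most $6K$. By \eqref{Qj}, the $\Pi_0^\perp$ parts of $u$ and of $P^1_{6K}P_{6K}^2u$ are therefore $O(\delta)$, and their $\Pi_0$ parts differ by $O(\delta^2)$. This proves the bound on $G-G^<$.

For the rest of the proof, constants may contain powers of $K$. Let $\Pi=\Pi_0\sum_{M\le a^{-1/3}}\Pi_M$. By Lemma \ref{high}, $\|\Pi_M\Pi^\perp S\|\le C(\delta+\sqrt aM^{3/2})$ for all $M$. With this bound in place of $\Sigma_M$, the argument for \eqref{pieces} gives
\begin{equation}\label{perp}
\|\Pi^\perp u\|_\infty^2\le C\delta^2,\qquad\overline{\|\Pi^\perp u\|^2}=\mathrm{const}\cdot f^2+O(\ell^2\delta^2)\quad\text{on }B_\ell .
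\end{equation}

Next let $m=(\mathcal B-2\Delta)^{-1}\Pi(1-Q_K^1Q_K^2)S$. This function is bounded and has frequencies at most $6K$, so its derivatives are bounded too. The difference $y=\Pi u-m$ solves
\[
(\mathcal B-2\Delta)y=\Pi Q_K^1Q_K^2S-V\Pi u .
\]
The first term on the right is $O(\delta^2)$ by \eqref{Qj}. Moreover $\|\Pi_M\Pi u\|\le CM^{-2}$ and $(1-2\Delta)^{-1}V\le C\delta^2$. Hence $\|\Pi_My\|\le C\delta^2M^{-2}$. Only $O(|\log a|)$ values of $M$ occur, so $y$ and $\mathcal By$ are $O(\delta^2)$. Thus $(-2\Delta+V)y=-Vm+O(\delta^2)$.

Let $y_1=(-2\Delta+V)^{-1}(V\,r\cdot\nabla m(0))$ on $\mathbb R^3$, with $V$ not periodized. It is odd and $O(\ell\delta^2)$. Put $z=y+(1-f)m(0)+y_1$. Since $1-f\le C\delta^2$ and $\ell^2V\le C\delta^2$, on $B_2$ we have $z=O(\delta^2)$ and
\[
(-2\Delta+V)z=-V\big(m-m(0)-r\cdot\nabla m(0)\big)+O(\delta^2)=O(\delta^2).
\]
Apply Lemma \ref{two} to $z$ with $M=1$. On $B_\ell$, the radial part of $\Pi u$ is then
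\[
f\,(m(0)+d)+(\bar m-m(0))+O(\ell^2\delta^2),\qquad d=O(\delta^2).
\]
Its non-radial part is $m-\bar m+O(\ell\delta^2)$ in the mean square over spheres. Since $\bar m-m(0)=O(\ell^2)$ and $m-\bar m=O(\ell)$, squaring gives
\[
\overline{\|\Pi u\|^2}=f^2\|m(0)+d\|^2+\overline{\|m\|^2}-\|m(0)\|^2+O(\ell^2\delta^2).
\]
By Bernstein's inequality, $|\overline{\|m\|^2}-\|m(0)\|^2|\le C\ell^2\osc\|m\|^2$ on $B_\ell$. Also $\|m\|^2=\rho^{-2}G+O(\delta^2)$ everywhere. Together with \eqref{perp} this proves (c).
\end{proof}

\subsection{A priori bounds}

\begin{lemma}\label{apr}
Let $V$ be soft and $s=s_*$. Assume $\mu_\sigma=\epsilon_\sigma+\hat V(0)\sum'_\tau\rho_\tau+O(\lambda a/\ell)$. Then $\osc G\prec\rho^2\delta^2+s_*\rho$. In regime (W), moreover, $\sh\prec\lambda^2/\ell$ and $\sn\prec\lambda\sqrt{q/\ell}$.
\end{lemma}

\begin{proof}
Let $\Gamma(x-y)=\sum'\la\tn_\sigma(x)\tn_\tau(y)\ra$, with the delta function at $x=y$ removed if $s=1$. It differs from $G$ by a constant, and its counterpart for the Fermi sea is non-positive. Comparing the energies of $\Psi$ and of the Fermi sea, and using $\la n\ra\le C\rho$, gives
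\begin{equation}\label{var}
\sh+\tfrac12\int V\Gamma\le C\lambda^2/\ell .
\end{equation}

In regime (W), Lemma \ref{pair}(c) and \eqref{Qj} give $\Gamma=\Gamma^{6K}+O(\rho^2\delta^2)$. By Lemma \ref{exc}, $|\Gamma|\prec q\sh+q\sqrt\sh+\rho^2\delta^2$. So \eqref{var} implies $\sh\prec\lambda\sh+\lambda\sqrt\sh+\lambda^2/\ell$. Since $\lambda\le a^\kappa$, we get $\sh\prec\lambda^2/\ell$. The bounds on $\Gamma$ and, by \eqref{shell}, on $\sn$ follow.

In regime (R), Lemma \ref{pair}(c) gives $\Gamma=P_{24K}\Gamma+O(\rho^2\delta^2)$. We have $\hat\Gamma\ge-\la n\ra\ge-C\rho$, and $ca\le\hat V\le Ca$ on $B_{48K}$. So \eqref{var} implies $L^{-3}\sum_k\theta(k/24K)|\hat\Gamma(k)|\le C(\rho^2\delta^2+K^3\rho)$.
\end{proof}

\subsection{Proof of Proposition \ref{Psoft}}

Keep $\mu$ fixed as in \eqref{mu}, and write $E[V]=L^{-3}\inf\cH$.

\emph{Step 1: truncation.} Let $V'\le V''$ be hard. Linear interpolation and $G\le C\rho^2f^2$ give
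\begin{equation}\label{mono}
0\le E[V'']-E[V']\le C\rho^2(\mathfrak a''-\mathfrak a').
\end{equation}
Let $V''=\min(V_\infty,j)$. As $j\to\infty$ at fixed $L$, monotone convergence of forms gives $E[V'']\to E[V_\infty]$ and $\mathfrak a''\to a$. Take $j$ so large that both differences are at most $a^3$.

Similarly to \cite{FS}, let $V'=V''1_{|x|\ge r_0}$ with $\int V'=1/a$; if $\int V''\le1/a$, let $V'=V''$. In the first case the scattering solution $f$ of $V'$ satisfies $f(r_0)\le8\pi a^2$. Using $(f-f(r_0))_+/(1-f(r_0))$ as a trial function for $V''$ shows that $a-\mathfrak a'\le Ca^3$.

\emph{Step 2: from hard to soft.} For $0\le t\le1$ let $V^t=(1-t)V'+g(t)W_{\ell_0}$, with $g(t)\in[0,g_{\ell_0}]$ chosen so that the scattering length is $a$. Then $V^1=V_{\ell_0}$, and $|E[V^0]-E[V_\infty]|\le C\rho^2a^3$ by \eqref{mono}. Since $\int W_{\ell_0}f^2\ge c$,
\[
0\le\dot g\le C\int V'f^2\le C\min\Big(\frac a{1-t},\frac1a\Big).
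\]
So Lemma \ref{pair}(a) applies to $U=(1-t+a^2)\dot V^t$. Integrating in $t$ gives $|E[V^1]-E[V^0]|\le C\lambda^2a^{1/3}|\log a|\le C\lambda^2\ell_*$.

\emph{Step 3: increasing the range.} In regime (W) we first lower $s$ from $1$ to $0$. By Lemma \ref{pair}(b) this costs $O(\lambda^2a)$. In both regimes we then apply Lemmas \ref{pair}(c) and \ref{apr} to $U=\ell\partial_\ell V_\ell$, and obtain
\[
|\ell\partial_\ell E[V_\ell]|\prec\lambda^2\ell+s_*\lambda\ell^2\le2\lambda^2\ell\qquad(\ell_0\le\ell\le\ell_*).
\]
Hence $|E[V_{\ell_*}]-E[V_{\ell_0}]|\prec\lambda^2\ell_*$.

\emph{Step 4: the linear term.} The resulting Hamiltonian is
\[
\cH_1+L^3E_*+\sum_\sigma\nu_\sigma\int\tn_\sigma,\qquad\nu_\sigma=(g_{\ell_*}-8\pi a)\psum_\tau\rho_\tau-\frac{s_*}2V_{\ell_*}(0).
\]
Removing the last term changes the energy per volume by at most $\sum|\nu_\sigma\la\tn_\sigma\ra|$ in regime (W), and $|\nu\la\tn\ra|$ in regime (R), evaluated in a ground state with or without that term. In regime (W), Lemma \ref{apr} bounds this by $C\lambda a\sn/\ell_*\prec\lambda^3\ell_*^{-3/2}$. In regime (R), comparison with the Fermi sea gives $g_{\ell_*}\la\tn\ra^2-2|\nu\la\tn\ra|\le V_{\ell_*}(0)\rho$. Since $|\nu|\le Ca\ell_*^{-3}$, we get $|\nu\la\tn\ra|\le C\sqrt a\,\ell_*^{-6}$. Both errors are $\prec\lambda^2\ell_*$.\qed

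\section{The soft model at weak coupling}\label{secW}

\begin{proof}[Proof of Proposition \ref{PW}]
Let $\ell=\ell_*$, so that $\lambda=\ell^{11}$. Let $V=tV_\ell$, and let $\Psi$ be a ground state of $\cH_t=\bH_0+\cW$. The derivative of the energy per volume is $\frac12\int V_\ell\Gamma$. It therefore suffices to show, uniformly in $x,y,t$, that
\begin{equation}\label{goalW}
a\Big|\Gamma(x-y)+2\sum_{\sigma\ne\tau}\int_k\hat V(k)I_{\sigma\tau}(k)e^{ik\cdot(x-y)}\Big|\prec\lambda^2\ell .
\end{equation}

Take $M=K/\ell$. By \eqref{der}, $Q_M^iu_n=O(a^{10})$, so we may replace $\Gamma$ by $\Gamma^M$. By Lemma \ref{apr}, $\alpha\prec\sqrt q\lambda/\ell$. By Lemma \ref{exc}, replacing $\Gamma^M$ by $2\re\sum_{\sigma\ne\tau}\la b_\sigma(x)b_\tau(y)\ra$ changes the left side of \eqref{goalW} by $\prec\lambda^3\ell^{-2}+\lambda^{5/2}\ell^{-11/4}$.

We also need a bound on the field $\phi_\sigma=\sum_{\tau\ne\sigma}V*\tn_\tau$. In $\|\phi_\sigma\Psi\|^2$, the terms with different spins are controlled by Lemma \ref{exc}. Those with equal spins sum to at most $C(q\|V\|_2^2+a^2\sup G^=+a^2q)$. Here $G^=\le CM^3q$, because $\|(P_Ma)_{x\sigma}\|^2\le CM^3$. Hence
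\[
\|\phi_\sigma(z)\Psi\|\prec a\sqrt q\,\ell^{-3/2}.
\]

As in \cite{GHNS1,GHNS2}, we write the energy denominator as a time integral. For $r\ge0$ let $\xi_r=e^{-rh_\sigma}P_M(1-v_\sigma)\delta_x$ and $\zeta_r=e^{rh_\sigma}v_\sigma\delta_x$. Put $b_\sigma=a_\sigma^*(\zeta_r)a_\sigma(\xi_r)$, which at $r=0$ is $b_\sigma(x)$. Define $b'_\tau$ in the same way at $y$. Then $[\bH_0,b_\sigma]=\partial_rb_\sigma$, and
\begin{equation}\label{uv}
\|\zeta_r\|_2^2\le C/(1+r),\qquad\|\xi_r\|_2^2\le C\min(M^3,M/r).
\end{equation}
Let $\beta(r)=\sum_{\sigma\ne\tau}\la b_\sigma b'_\tau\ra$. Commutators with $\cH_t$ have zero expectation, so
\begin{equation}\label{beta}
-\beta'(r)=\sum_{\sigma\ne\tau}\big\la[\cW,b_\sigma]b'_\tau+[\cW,b'_\tau]b_\sigma+[b_\sigma,[\cW,b'_\tau]]\big\ra .
\end{equation}
We integrate up to $r=a^{-10}$, where $\beta$ is negligible by \eqref{uv}.

The field $\phi_\sigma$ is a multiplication operator in the positions of the other spins, and $[\cW,b_\sigma]=a_\sigma^*(\phi_\sigma\zeta_r)a_\sigma(\xi_r)-a_\sigma^*(\zeta_r)a_\sigma(\phi_\sigma\xi_r)$. Fixing those positions and using translation invariance,
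\[
\|[\cW,b_\sigma]^*\Psi\|\le2\|\xi_r\|_2\|\zeta_r\|_2\|\phi_\sigma(0)\Psi\|.
\]
The proof of Lemma \ref{exc} gives $\sum_\tau\|b'_\tau\Psi\|\prec\alpha$ for every $r$. Thus the first two terms of \eqref{beta} contribute $\prec aq\cdot a\sqrt q\,\ell^{-3/2}\cdot\alpha\sqrt M\prec\lambda^3\ell^{-3}$ to \eqref{goalW}.

The double commutator equals $-L^{-3}\sum_k\hat V(k)Z_\sigma(k)Z'_\tau(-k)$, where
\[
Z_\sigma(k)=a_\sigma^*(\zeta_r)a_\sigma(e^{-ik\cdot}\xi_r)-a_\sigma^*(e^{ik\cdot}\zeta_r)a_\sigma(\xi_r)
\]
and $Z'$ is defined at $y$. Using \eqref{wick1} twice, we replace $Z_\sigma(k)$ by its value $\la\xi_r,e^{ik\cdot}\zeta_r\ra$ in the Fermi sea, and likewise $Z'$. By \eqref{uv}, the error in \eqref{goalW} is
\[
\prec a\|\hat V\|_1M\,q\sqrt{q\sn}\prec\lambda^{5/2}\ell^{-17/4}.
\]
The $r$-integral of the product of the two Fermi sea values is $e^{ik\cdot(x-y)}I_{\sigma\tau}(k)$, apart from the cutoffs in $r$ and in momentum. These are negligible by \eqref{uv} and the rapid decay of $\hat V$ beyond $1/\ell$. Since $\lambda=\ell^{11}$, all errors are $\prec\lambda^2\ell$. This proves \eqref{goalW}.
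\end{proof}

\section{The soft model in the ring regime}\label{secR}

Let $\ell=\ell_*$, $\eta=\ell^8$ and $w=w_\ell$. In this section $w_z=w(\cdot-z)$ for $z\in\Lambda$. Write $V=tV_\ell=g\,w*w$, and let $\Psi$ be a ground state of $\cH_t$. Put
\[
\Upsilon=g\|(w*\tn)(0)\Psi\|^2,\qquad\Upsilon_0=\int_k\int_\omega\frac{\hat V\chi}{1+\hat V\chi}.
\]
Then $E_{\rm soft}=\int_0^1\Upsilon\,dt/2t$, and $\int_0^1\Upsilon_0\,dt/2t$ is the ring sum in Proposition \ref{PR}. Comparison with the Fermi sea gives
\begin{equation}\label{aprR}
L^{-3}\la\bH_0\ra+\tfrac12\Upsilon\le\tfrac12V(0)\rho\le Ct\ell^{-3}.
\end{equation}
Also $\Upsilon_0\le V(0)\rho$. So $t\le\eta$ contributes $O(\ell^5)$ to both integrals, and from now on $t\ge\eta$.

We write $X\lesssim X'$, or $X=O_\eta(X')$, if $|X|\le C\eta^{-C'}X'$ with a universal exponent $C'$ that does not depend on $\kappa_0$. Let $\tau=\rho^{-1/60}\le a^{1/120}$. We will prove
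\begin{equation}\label{goalR}
|\Upsilon-\Upsilon_0|\le C\ell^3+O_\eta(\tau^{1/4}).
\end{equation}
For small enough $\kappa_0$ the right side is $O(\ell^3)$, and a last step at the end of the section gives Proposition \ref{PR}. Let $\Omega=\{\eta\le|\omega|\le1/\eta\}$. By \eqref{Lind},
\begin{equation}\label{tail}
\int_k\int_{\omega\notin\Omega}\hat V\chi\le Ct\eta\ell^{-5}=Ct\ell^3 .
\end{equation}

\subsection{Fluctuation operators}

Call a function \emph{admissible} with center $z$ if it and its derivatives are $O_\eta(\la x-z\ra^{-N})$ for every $N$, with distances taken on the torus. The exponents may depend on $N$ and on the order of the derivative. Every estimate below uses only finitely many of these bounds. An operator on $L^2(\Lambda)$ is admissible if it is the sum of a differential operator of bounded order with admissible coefficients, and an operator whose kernel is admissible in both variables. The product of admissible operators with centers $z,z'$ is $\la z-z'\ra^{-N}$ times an admissible operator.

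For admissible $A$ define
\[
\mathsf O(A)=\rho^{-1}\big(\dG(A)-q\tr Av\big),
\]
where $\dG$ includes the sum over spins. Note that $q\tr Av=O_\eta(\rho)$. Let $\cI_j$ consist of the superpositions, of total weight $\lesssim1$, of products of at least $j$ such operators. The number of factors is bounded and the centers are arbitrary. By Lemma \ref{point} and \eqref{der}, $\|\partial^\alpha u_n\|_\infty\lesssim1$. Normal ordering therefore gives
\begin{equation}\label{crude}
\|Z\Psi\|\lesssim1,\qquad\|\partial^\alpha a_xZ\Psi\|\lesssim\sqrt\rho\qquad(Z\in\cI_0).
\end{equation}
The interaction in $\cH_t$ is $\frac12g\rho^2\int\mathsf O(w_z)^2dz$. We have
\begin{align}
[\mathsf O(A),\mathsf O(A')]&=\rho^{-1}\mathsf O([A,A'])+\rho^{-2}q\tr([A,A']v),\label{c1}\\
[\cH_t,\mathsf O(A)]&=\mathsf O([-\Delta,A])+gq\int\tr([w_z,A]v)\,\mathsf O(w_z)\,dz\notag\\
&\quad+\frac{g\rho}2\int\{\mathsf O(w_z),\mathsf O([w_z,A])\}\,dz.\label{c2}
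\end{align}
In particular $[\cH_t,\cI_j]\subset\cI_j$. By \eqref{aprR}, $\sh\lesssim1$ and $\|\mathsf O(w)\Psi\|\lesssim\rho^{-1/2}$.

\begin{lemma}[Law of large numbers]\label{LLN}
For admissible $A$, $\|\mathsf O(A)\Psi\|\lesssim\tau$. Consequently $\la Z\ra=O_\eta(\tau)$ for $Z\in\cI_1$.
\end{lemma}

\begin{proof}
By \eqref{c1}, the claim for $A$ implies the claim for $A^*$. With $\Xi=\dG(A)\Psi$ we have
\begin{equation}\label{dual}
\|\Xi\|^2=\int\la a_x\Xi,(A\psi_1)(x)\ra dx,\qquad\|\partial^\alpha a_x\Xi\|\lesssim\rho^{3/2}.
\end{equation}

Suppose $k_F\le\rho^{-1/30}$. Then $\|\nabla\psi_1\|^2\le\sh+k_F^2\la n\ra\lesssim\rho\tau^4$. If $A$ annihilates constants, move all derivatives but one onto $a_x\Xi$ in \eqref{dual}, and use $\|\psi_1(x)-\psi_1(y)\|\le|x-y|\|\nabla\psi_1\|$ for the kernel part. This gives $\|\Xi\|\lesssim\rho\tau$. Also $q\tr Av=O_\eta(\rho k_F)$, so the claim holds for such $A$ and for their adjoints. What remains of a general $A$ is multiplication by the function $A1$. This function is a multiple of $w_z$ plus a sum of derivatives $\partial_j\varphi_j=[\partial_j,\varphi_j]$ of admissible functions. Both kinds of term have been dealt with.

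Suppose $k_F>\rho^{-1/30}$, so that $q\le C\rho^{11/10}$. Since $\|Q_2\psi_1\|^2\le\sh\lesssim1$, \eqref{dual} proves the claim for $AQ_2$, and by taking adjoints for $Q_2AP_2$. The operator $P_2AP_2$ is a superposition, of total weight $\lesssim1$, of the operators $|P_4\delta_x\ra\la P_4\delta_y|$. For each of these, \eqref{wick1} bounds $\rho^2\|\mathsf O\Psi\|^2$ by $C(q+q\sqrt{q\sn})$. By \eqref{shell}, $\sn\lesssim\sqrt q$. So this is $\lesssim q^{7/4}\le C\rho^2\tau^2$.
\end{proof}

Call an operator \emph{negligible} if it is the sum of an element of $\cI_2$ and of some $\mathsf O(A)$ with $Av=vA=0$. We do not show that negligible operators are small on $\Psi$ compared with $\rho^{-1/2}$. The following weaker statement suffices.

\begin{lemma}\label{neg}
Let $Z,Z'\in\cI_1$, let $\mathsf R$ be negligible, and let $j\ge1$ be an integer. Then
\[
\|\cL^{j/2}Z\Psi\|^2\lesssim\rho^{-1},\qquad\|\cL^{j/2}\mathsf R\Psi\|^2+|\la\cL Z\Psi,Z'\cL Z\Psi\ra|\lesssim\rho^{-1}\tau^{1/2}.
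\]
\end{lemma}

\begin{proof}
Since $\cL\Psi=0$,
\[
\|\cL^{1/2}Z\Psi\|^2+\|\cL^{1/2}Z^*\Psi\|^2=\la[Z^*,[\cH_t,Z]]\ra .
\]
By \eqref{c1} the right side is $O_\eta(\rho^{-1})$. For negligible $\mathsf R$ we have $[\mathsf R^*,\cI_1]\subset\rho^{-1}\cI_1$; here we use that the trace in \eqref{c1} vanishes if $Av=vA=0$. So $\|\cL^{1/2}\mathsf R\Psi\|^2\lesssim\tau/\rho$ by Lemma \ref{LLN}.

We have $\cL^{j-1}Z\Psi\in\cI_1\Psi$, so the bounds for general $j$ follow from the Cauchy--Schwarz inequality for the form of $\cL$. So does the last bound, since that term equals $\la Z\Psi,\cL\,Z'[\cH_t,Z]\Psi\ra$ and $Z'[\cH_t,Z]\in\cI_2$.
\end{proof}

\subsection{The density response}

Let $\nu(dk,dE)$ be the joint spectral measure of $(\cP,\cL)$ in the vector $\sqrt g\rho\,\mathsf O(w)\Psi$, with $\cP$ as in Section \ref{secS}. Its total mass is $\Upsilon$.

\begin{lemma}\label{resp}
For $\omega\in\Omega$ there is a self-adjoint $U_\omega\in\cI_1$ such that, for $j\ge1$,
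\begin{equation}\label{U}
\big\|\cL^{j/2}\big(U_\omega\Psi-(\cL^2+\omega^2)^{-1}\mathsf O(w)\Psi\big)\big\|\lesssim\rho^{-1/2}\tau^{1/4}.
\end{equation}
If $m$ is real and even, and $m$ and its derivatives are $O_\eta(1)$, then
\begin{equation}\label{G}
\int m(k)\frac{2E}{E^2+\omega^2}\,d\nu=\int_km\,\frac{\hat V\chi}{1+\hat V\chi}+O_\eta(\tau^{1/4}).
\end{equation}
\end{lemma}

\begin{proof}
Write $k=p-p'$ and $e=p^2-p'^2$. Then
\[
\chi(k,\omega)=q\int_{p'}\frac{v(p')-v(p)}{e-i\omega}=q\int_{p'}v(p')\frac{2e}{e^2+\omega^2}.
\]
The last form shows that the $k$-derivatives of $g\chi\ge0$ are $O_\eta(\la k\ra^C)$. Let $\Theta=1-(1-\theta(p))(1-\theta(p'))$, which equals $1$ whenever $v(p)\ne v(p')$. The operator $A_\omega$ with momentum matrix elements
\[
L^{-3}\frac{\hat w(k)\,\Theta}{(1+\hat V(k)\chi(k,\omega))(e-i\omega)}
\]
is admissible, and $A_\omega^*=-A_\omega$. By \eqref{c2}, the part of $[\cH_t,\mathsf O(A_\omega)]-i\omega\mathsf O(A_\omega)$ that is linear in $\mathsf O$ has matrix elements
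\[
L^{-3}\hat w\,\frac{\Theta+\hat V\chi}{1+\hat V\chi}=L^{-3}\hat w\Big(1-\frac{(1-\theta(p))(1-\theta(p'))}{1+\hat V\chi}\Big).
\]
Hence
\[
[\cH_t,\mathsf O(A_\omega)]=i\omega\mathsf O(A_\omega)+\mathsf O(w)+\mathsf R_\omega
\]
with $\mathsf R_\omega$ negligible. Thus $\mathsf O(A_\omega)\Psi=(\cL-i\omega)^{-1}(\mathsf O(w)+\mathsf R_\omega)\Psi$. By Lemma \ref{neg}, \eqref{U} holds for $U_\omega=\mathsf O(A_\omega-A_{-\omega})/2i\omega$.

Let $w^m=m(-i\nabla)w$, so that $\|\mathsf O(w^m)\Psi\|\lesssim\rho^{-1/2}$. By \eqref{U}, the left side of \eqref{G} equals, up to $O_\eta(\tau^{1/4})$,
\[
2g\rho^2\re\la\mathsf O(w^m)\Psi,\cL U_\omega\Psi\ra=g\rho^2\la[\mathsf O(w^m),[\cH_t,U_\omega]]\ra .
\]
Now $[\cH_t,U_\omega]=\frac12\mathsf O(A_\omega+A_{-\omega})$ up to a negligible operator. By \eqref{c1} and Lemma \ref{LLN}, we obtain $\frac12gq\tr([w^m,A_\omega+A_{-\omega}]v)+O_\eta(\tau)$. This trace term is the integral on the right of \eqref{G}.
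\end{proof}

Integrate \eqref{G} with $m=1$ over $\Omega$. Since $\int_\omega2E/(E^2+\omega^2)\le1$, \eqref{tail} gives
\begin{equation}\label{lower}
\Upsilon\ge\Upsilon_0-Ct\ell^3-O_\eta(\tau^{1/4}).
\end{equation}

\subsection{The sum rule}

Write $a^+=a$, $a^-=a^*$, $v^+=v$ and $v^-=1-v$. Let $\phi=V*\tn$ and
\[
\phi^\pm(x)=\phi(x)\mp\tfrac12V(0)=\int w(x-z)X_z^\pm\,dz,\qquad X_z^\pm=g\rho\,\mathsf O(w_z)\mp\tfrac12V(0).
\]
With $h=-\Delta-k_F^2$ acting on $x$, we have for $\Xi\in\mathcal F$
\begin{equation}\label{pull}
(\cL\pm h)a_x^\pm\Xi=a_x^\pm\cL\Xi\mp a_x^\pm\phi^\pm(x)\Xi .
\end{equation}
For functions $T,T':\Lambda\to\mathcal F\otimes\mathbb C^q$ put $(T,T')=L^{-3}\int\la T(x),T'(x)\ra dx$. The operator $\cL\pm h$ is non-negative on the range of $v^\mp$. Define
\[
I_\pm=\big(v^\mp a^\pm\Psi,(\cL\pm h)a^\pm\Psi\big)\ge0 .
\]

\begin{lemma}\label{sum}
$\Upsilon+I_++I_-=\int_k\int_\omega\hat V\chi+O_\eta(\tau)$.
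\end{lemma}

\begin{proof}
Let $Z=a_0^*(va)_0-(va)_0^*a_0$, summed over the spins. By \eqref{pull},
\[
I_++I_-=-\re\la(\tn(0)+Z)\phi(0)\ra+\tfrac12V(0)\sn .
\]
Here $\re\la\tn(0)\phi(0)\ra=\Upsilon$. Let $\check v$ be the kernel of $v$, and let $\varrho(y)=\re\la a_0^*a_y\ra$. Since $Z^*=-Z$,
\[
\re\la Z\phi(0)\ra=\tfrac12\la[Z,\phi(0)]\ra=\int(V(y)-V(0))\check v(y)\varrho(y)\,dy .
\]
The integral $\int\check v\varrho$ is the density of particles inside the Fermi balls, so $\frac12\sn+\int\check v\varrho=\frac12(\rho+\la n\ra)$. Hence
\[
\Upsilon+I_++I_-=\tfrac12V(0)(\rho+\la n\ra)-\int V\check v\varrho .
\]
Apply Lemma \ref{LLN} to $w$ and to the kernel $w(x)(W_\ell\check v)(x-y)$. Up to $O_\eta(\tau)$, the right side becomes $V(0)\rho-q\int V\check v^2=\int_k\int_\omega\hat V\chi$.
\end{proof}

\begin{lemma}\label{Ipm}
$\displaystyle I_\pm\ge\frac12\int_k\int_\omega\frac{(\hat V\chi)^2}{1+\hat V\chi}-Ct\ell^3-O_\eta(\tau^{1/4})$.
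\end{lemma}

\begin{proof}
Let $J^\pm(x)=a_x^\pm\phi^\pm(x)\Psi$. By \eqref{pull} and positivity, every $T$ in the range of $v^\mp$ gives
\begin{equation}\label{trial}
I_\pm\ge2\re(T,J^\pm)-(T,(\cL\pm h)T).
\end{equation}

\emph{Step 1: factorization.} Let $\Xi\in\cL\cI_1\Psi$ and $\Xi'\in\mathcal F$. Let $\varphi,\varphi'$ be admissible functions with centers $y,y'$, and write $a^\pm(\varphi)=\int\varphi(x)a_x^\pm dx$. For the lower sign assume $v\varphi=0$. We claim
\begin{equation}\label{wick2}
\big|\la a^\pm(\varphi)\Xi,a^\pm(\varphi')\Xi'\ra-q\la\varphi,v^\pm\varphi'\ra\la\Xi,\Xi'\ra\big|\lesssim\sqrt\rho\,\tau^{1/4}\|\Xi'\|\,\la y-y'\ra^{C_\pm},\qquad C_-=0 .
\end{equation}
For the upper sign the difference is $\rho\la\mathsf O(A)\Xi,\Xi'\ra$ with $A$ of rank one. The required bounds on $A$ grow polynomially in $|y-y'|$, and Lemma \ref{neg} applies with $Z'=\mathsf O(A)^*\mathsf O(A)$.

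For the lower sign the difference is $-\la\Xi'',\Xi'\ra$, with $\Xi''=\dG(|\varphi\ra\la\varphi'|)\Xi$. Let $N=\dG(|\varphi\ra\la\varphi|)$ and $N'=\dG(|\varphi'\ra\la\varphi'|)$. Normal ordering and the Cauchy--Schwarz inequality in the spin sums, as in \eqref{cre}, give
\[
\|\Xi''\|^2\le|\la\Xi,NN'\Xi\ra|+O_\eta(1).
\]
The last term collects the one-body terms and uses $\|\Xi\|^2\lesssim1/\rho$. Since $v\varphi=0$, we have $NN'\in\rho^2\cI_1$, whatever the centers are. Lemma \ref{neg} gives $\|\Xi''\|^2\lesssim\rho\tau^{1/2}$, and \eqref{wick2} follows.

\emph{Step 2: the trial function.} Choose smooth radial cutoffs with values in $[0,1]$ as follows. The function $\zeta_{\rm out}$ equals $1$ for $k_F+2\eta\le|p|\le1/\eta$, and is supported in $k_F+\eta\le|p|\le2/\eta$. The function $\zeta_{\rm in}$ equals $1$ on $B_{(1-\eta)k_F}$, is supported in $B_{k_F}$, and depends only on $p/k_F$ and $\eta$. Let
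\[
(\zeta,\zeta')=(\zeta_{\rm out},\theta)\ \text{ for the upper sign},\qquad(\zeta,\zeta')=(\zeta_{\rm in},\zeta_{\rm out})\ \text{ for the lower sign}.
\]
For the upper sign the kernel $\check\zeta$ is admissible. For the lower sign it has range $1/k_F$, which may be arbitrarily large, but $\|\check\zeta\|_1\lesssim1$ and $q\|\check\zeta\|_\infty\le C\rho$. The same holds for $\zeta^2$.

Let $b(p,p')$ be a Schwartz function with seminorms $\lesssim1$, and let $\Xi\in\mathcal F$. Define
\[
[b;\Xi](x)=\iint\check b(x-y,x-z)\,a_y^\pm e^{iz\cdot\cP}\Xi\,dy\,dz,\qquad\check b(y,z)=\frac1{L^6}\sum_{p',k}b(p'+k,p')e^{ip'\cdot y+ik\cdot z}.
\]
Suppose $\Xi\in\cL\cI_1\Psi$, and for the lower sign suppose $v(p')b=0$. Integrating \eqref{wick2} against the kernels gives
\begin{equation}\label{wick3}
\big(\zeta[b;\Xi],[b';\Xi']\big)=q\int_{p'}v^\pm(p')\big\la\Xi,(\zeta\bar bb')(p'+\cP,p')\,\Xi'\big\ra+O_\eta\big(\sqrt\rho\,\tau^{1/4}\|\Xi'\|\big).
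\end{equation}
Here $\zeta$ acts on $x$ on the left, and is a function of $p$ on the right. The formula also holds with $\zeta^2$. Its main term is $O_\eta(\rho\|\Xi\|\|\Xi'\|)$, since $p'$ or $p$ is confined to the Fermi ball.

With $k=p-p'$ and $e=p^2-p'^2$, we take
\[
T=\zeta\int_{\omega\in\Omega}[b_\omega;\Xi_\omega],\qquad b_\omega=\hat w(k)\zeta'(p')\frac{\pm e}{e^2+\omega^2},\qquad\Xi_\omega=2g\rho\,\cL U_\omega\Psi .
\]

\emph{Step 3: evaluation.} On the support of $\zeta$, the function $J^\pm$ agrees with $[\theta(\eta p/2)\hat w(k);X_0^\pm\Psi]$. By \eqref{pull},
\[
(\cL\pm h)[b;\Xi]=[b;\cL\Xi]+[\pm eb;\Xi]\mp\iint\check b(x-y,x-z)\,a_y^\pm\phi^\pm(y)e^{iz\cdot\cP}\Xi\,dy\,dz .
\]
By Lemma \ref{neg} and $V(0)\lesssim1/\rho$, we have $\|X^\pm_{z'}e^{iz\cdot\cP}\Xi_\omega\|\lesssim\rho^{-1/2}\tau^{1/4}$, uniformly in $z,z'$. By \eqref{wick2}, the last term therefore contributes $O_\eta(\tau^{1/4})$ to \eqref{trial}. For its contracted part we use $q\|\check v\|_\infty\le C\rho$ with the upper sign, and $q\|\check\zeta\|_\infty\le C\rho$ with the lower sign.

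To the other terms we apply \eqref{wick3}. In its main term we replace $X_0^\pm$ by $g\rho\,\mathsf O(w)$. By \eqref{U} we may also replace $U_\omega\Psi$ by $(\cL^2+\omega^2)^{-1}\mathsf O(w)\Psi$. Each replacement costs $O_\eta(\tau^{1/4})$. On the support of $v^\pm(p')\zeta(p)$ we have $\pm e=|e|$. Put
\[
\mathsf F=\zeta(p)\zeta'(p')\int_{\omega\in\Omega}\frac{2E}{E^2+\omega^2}\,\frac{|e|}{e^2+\omega^2},\qquad\text{so that}\qquad0\le\mathsf F\le\frac1{E+|e|}.
\]
Up to $O_\eta(\tau^{1/4})$, the right side of \eqref{trial} is
\begin{align*}
q\int_{p'}v^\pm(p')\int\hat V(k)\big(2\mathsf F-(E+|e|)\mathsf F^2\big)d\nu&\ge q\int_{p'}v^\pm(p')\int\hat V\mathsf F\,d\nu\\
&=\int_{\omega\in\Omega}\int\hat V\chi_\pm\frac{2E}{E^2+\omega^2}\,d\nu,
\end{align*}
where
\[
\chi_\pm(k,\omega)=q\int_{p'}v^\pm(p')\zeta(p)\zeta'(p')\frac{\pm e}{e^2+\omega^2}.
\]
The function $m=\hat V\chi_\pm$ satisfies the assumptions of \eqref{G}. To see this, integrate over the variable that lies in the Fermi ball; for the lower sign note that $v^-\zeta'=\zeta'$. Hence
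\[
I_\pm\ge\int_k\int_{\omega\in\Omega}\hat V\chi_\pm\frac{\hat V\chi}{1+\hat V\chi}-O_\eta(\tau^{1/4}).
\]
Finally $0\le\chi_\pm\le\chi/2$, and by the choice of the cutoffs
\[
\int_k\int_\omega\hat V\Big(\frac\chi2-\chi_\pm\Big)=\frac q2\int_p\int_{p'}v^\mp(p)v^\pm(p')\big(1-\zeta(p)\zeta'(p')\big)\hat V(p-p')\le Ct\eta\ell^{-4}.
\]
Together with \eqref{tail} this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PR}]
By Lemmas \ref{sum} and \ref{Ipm},
\[
\Upsilon\le\int_k\int_\omega\Big(\hat V\chi-\frac{(\hat V\chi)^2}{1+\hat V\chi}\Big)+Ct\ell^3+O_\eta(\tau^{1/4}).
\]
The integral equals $\Upsilon_0$. With \eqref{lower} this proves \eqref{goalR}, even with $Ct\ell^3$ in place of $C\ell^3$. Integrating against $dt/2t$ over $[\eta,1]$ gives an error $C\ell^3+C\eta^{-C'}a^{1/480}$, with $C'$ universal. We now fix $\kappa_0$ so small that $\ell^{-8C'}a^{1/480}\le\ell^3$ for $\ell=a^{\kappa_0}$.
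\end{proof}

\end{document}
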